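\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\mf}{\mathfrak}
\title{Torsion, orientation and Kontsevich's theorem modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $p$ be a prime. We show that every weight system with values in $\FF_p$ comes from a Vassiliev invariant of knots if and only if the group of chord diagrams has no $p$-torsion. In particular, there is a universal Vassiliev invariant over $\ZZ$ if and only if this group is torsion free. We combine this criterion with a family of metric Lie algebras in odd characteristic to obtain an alternative: either Kontsevich's theorem is false over $\FF_p$ for every odd $p$, or a rational Vassiliev invariant distinguishes some knot from its reverse. We do not determine which of the two holds.
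\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

A Vassiliev invariant of degree at most $n$ has a symbol, which is a linear function on the group $\cA_n$ of chord diagrams with $n$ chords modulo the one-term and four-term relations. Linear functions on $\cA_n$ are called weight systems, and those which are symbols are called integrable. The basic result of the theory is the following:

\begin{thm*}[Kontsevich~\cite{Ko}, see also~\cite{BN}]
Every weight system with values in $\QQ$ is integrable.
\end{thm*}

The known proofs all introduce denominators, and it is an old question whether the statement holds with other coefficients~\cite{BS}. A second question is whether the groups $\cA_n$ have torsion. If they have none, the theorem extends formally to all coefficients. Our first result is the converse, so that these two questions are in fact the same (see Theorem~\ref{thm:main}):

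\begin{thm*}
Let $p$ be a prime. Every weight system with values in $\FF_p$ is integrable if and only if none of the groups $\cA_n$ has $p$-torsion.
\end{thm*}

The proof rests on an elementary remark. A weight system modulo $p^k$ need not lift modulo $p^{k+1}$, but a Vassiliev invariant always does, provided its degree is allowed to increase. The obstructions to bringing the degree back down are weight systems with values in $\FF_p$.

A third question is whether rational Vassiliev invariants can tell a knot from the same knot with the opposite orientation. For every odd $p$ we construct a Lie algebra in characteristic $p$ whose weight system is sensitive to orientation. Together with the previous theorem, this shows that the first and third questions are linked (see Theorem~\ref{thm:alt}):

\begin{thm*}
At least one of the following holds.
\begin{enumerate}
\item For every odd prime $p$, some weight system with values in $\FF_p$ is not integrable.
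\item Some rational Vassiliev invariant distinguishes a knot from its reverse.
\end{enumerate}
\end{thm*}

Hence a proof of Kontsevich's theorem over $\FF_p$, for a single odd $p$, would show that rational invariants detect orientation. We emphasize that this falls short of an unconditional counterexample: we expect (1) to hold, but we prove neither statement separately.

Sufficient conditions for integrability with general coefficients were given by Hutchings~\cite{Hu}. Boavida de Brito and Horel~\cite{BH} obtained positive $p$-local results in degrees which are small compared with $p$. The closest earlier work we know of concerns string links with two strands, where computer calculations reported by Stanford~\cite{St} exhibit both $2$-torsion and a weight system modulo $2$ which does not integrate. Our argument shows that the first phenomenon always forces the second.

The evidence on the third question goes against (2). Rational invariants do not detect orientation up to degree $12$~\cite{Kn}, and the relevant spaces of diagrams vanish at three loops~\cite{MO} and at four loops~\cite{Ku26}. If (2) is false, then rational invariants do not even separate prime unoriented knots~\cite{Ku96}.

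\section{The groups $\cA_n$}

\subsection{The Vassiliev filtration}
We recall some definitions from~\cite{BN,CDM}. Let $\cK$ be the free abelian group on isotopy classes of oriented knots. A singular knot with $m$ double points has resolutions $K_\eta$ for $\eta\in\{0,1\}^m$, where $1$ stands for a positive crossing and $0$ for a negative one. We identify it with
\[
\sum_\eta(-1)^{m-|\eta|}K_\eta\in\cK,
\]
and denote by $\cK_m$ the span of these elements. This is a decreasing filtration.

\begin{defi}
An invariant of degree at most $n$ with values in an abelian group $G$ is a homomorphism $\cK/\cK_{n+1}\to G$.
\end{defi}

\subsection{Weight systems}
Let $\cA_n$ be the free abelian group on diagrams of $n$ chords on an oriented circle, modulo the one-term and four-term relations. It is finitely generated. Realizing a diagram by a singular knot defines a surjective homomorphism
\[
\varphi_n:\cA_n\longrightarrow\cK_n/\cK_{n+1}.
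\]

\begin{defi}
A weight system of degree $n$ with values in $G$ is a homomorphism $\cA_n\to G$. The symbol in degree $n$ of an invariant $v$ of degree at most $n$ is $v\circ\varphi_n$. A weight system is integrable if it is the symbol of an invariant with values in the same group $G$.
\end{defi}

If the symbol of $v$ in degree $n$ vanishes, then $v$ has degree at most $n-1$. Kontsevich's theorem says exactly that the kernel of $\varphi_n$ is finite.

We write $K^*$ and $D^*$ for the knot and the diagram obtained by reversing the orientation. Reversal preserves the signs of crossings, so it preserves the filtration and commutes with $\varphi_n$.

\begin{rmk}\label{rmk:line}
Cutting the circle identifies $\cA_n$ with the group of chord diagrams on an oriented line modulo the same relations. This holds over $\ZZ$, since moving the cut changes a diagram by an integral combination of four-term relations~\cite{BN}.
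\end{rmk}

\section{A criterion for integrability}

In this section $p$ is any prime. We first show that applying an arbitrary function to the values of an invariant modulo $p^k$ gives again a Vassiliev invariant. This uses the classical fact, familiar from Mahler expansions, that all maps between finite cyclic $p$-groups are polynomial.

\begin{prop}\label{prop:compose}
Let $v$ be an invariant of degree at most $n$ with values in $\ZZ/p^k$, and let $s:\ZZ/p^k\to\ZZ/p^l$ be any map of sets. Then the knot invariant $K\mapsto s(v(K))$ has degree at most $n(lp^k-1)$.
\end{prop}

\begin{proof}
Put $r=lp^k$. Regard $s$ as a $p^k$-periodic function on $\ZZ$, and let $E$ be the shift operator. In $\ZZ[E]$ we have
\[
(E-1)^{p^k}\equiv E^{p^k}-1\pmod p.
\]
Hence $(E-1)^r$ lies in the ideal generated by $E^{p^k}-1$ and $p^l$, and it kills $s$. By Newton's formula there are $b_j\in\ZZ/p^l$ such that
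\begin{equation}\label{eq:newton}
s(x)=\sum_{j<r}b_j\binom{x}{j}\qquad\text{for all }x\in\ZZ.
\end{equation}

Fix a singular knot with $m$ double points. M\"obius inversion gives
\[
v(K_\eta)=\sum_{I\subset\{1,\dots,m\}}c_I\prod_{i\in I}\eta_i,
\]
where $c_I$ is the value of $v$ on the singular knot obtained by keeping the double points in $I$ and resolving the others negatively. In particular $c_I=0$ when $|I|>n$. Lifting the remaining coefficients to $\ZZ$, we get a polynomial $F\in\ZZ[\eta_1,\dots,\eta_m]$ of degree at most $n$ with $v(K_\eta)\equiv F(\eta)\pmod{p^k}$.

Now $\binom{F}{j}$ is a rational polynomial of degree at most $nj$ taking integer values on the cube. If $m>nj$, each of its monomials omits a variable, so that
\[
\sum_\eta(-1)^{m-|\eta|}\binom{F(\eta)}{j}=0
\]
in $\ZZ$. By~\eqref{eq:newton}, the alternating sum of the $s(v(K_\eta))$ vanishes as soon as $m>n(r-1)$.
\end{proof}

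\begin{prop}\label{prop:torsion}
Suppose that $\cA_n$ has a cyclic direct summand of order $p^k$ with $k\geq1$. Then there is a non-integrable weight system with values in $\FF_p$ whose degree $m$ satisfies
\[
n\leq m\leq n(k+1)p^k.
\]
\end{prop}

\begin{proof}
Assume that all weight systems with values in $\FF_p$ in this range of degrees are integrable. Let $x$ generate the given summand, and choose $w:\cA_n\to\FF_p$ with $w(x)=1$. Let $v_1$ be an invariant of degree at most $n$ with symbol $w$.

We construct by induction invariants $v_j$ with values in $\ZZ/p^j$, for $j\leq k+1$, each of degree at most $n$ and lifting the previous one. Suppose that $v_j$ is given, with $j\leq k$. Apply Proposition~\ref{prop:compose} to a set-theoretic section of $\ZZ/p^{j+1}\to\ZZ/p^j$. It shows that $v_j$ has a lift of degree at most $n(j+1)p^j$. Choose a lift $u$ whose degree $m$ is as small as possible.

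Suppose that $m>n$. Then $v_j$ vanishes on $\cK_m$, so the symbol of $u$ in degree $m$ takes its values in
\[
p^j\ZZ/p^{j+1}\ZZ\cong\FF_p.
\]
By assumption, it is the symbol of an invariant $u'$ with values in this subgroup. Then $u-u'$ is a lift of $v_j$ of degree less than $m$, contrary to the choice of $u$. Hence $m\leq n$, and we set $v_{j+1}=u$.

The symbol of $v_{k+1}$ is a homomorphism $\cA_n\to\ZZ/p^{k+1}$ lifting $w$. It sends $x$ to a unit, which has additive order $p^{k+1}$. This is impossible since $p^kx=0$.
\end{proof}

\begin{thm}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item Every weight system with values in $\FF_p$ is integrable.
\item For every $n$, the group $\cA_n$ has no $p$-torsion.
\item Every weight system with values in a $\ZZ_{(p)}$-module is integrable.
\end{enumerate}
\end{thm}

\begin{proof}
Since $\cA_n$ is finitely generated, Proposition~\ref{prop:torsion} shows that (1) implies (2). Clearly (3) implies (1).

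Assume (2). Each $\cA_i\otimes\ZZ_{(p)}$ is then free. The surjection $\varphi_i$ has finite kernel by Kontsevich's theorem, so it becomes an isomorphism over $\ZZ_{(p)}$. Therefore $(\cK/\cK_n)\otimes\ZZ_{(p)}$ is an iterated extension of free modules, hence free, and the exact sequence
\[
0\to\cA_n\otimes\ZZ_{(p)}\to(\cK/\cK_{n+1})\otimes\ZZ_{(p)}\to(\cK/\cK_n)\otimes\ZZ_{(p)}\to0
\]
splits. This gives (3).
\end{proof}

\section{Lie algebras and reversal}

In this section $p$ is odd. Our goal is the following:

\begin{prop}\label{prop:odd}
There is a chord diagram $D$ with $n<9p^4$ chords such that $D-D^*\notin p\cA_n$.
\end{prop}

\subsection{Universal weight systems}
Let $R$ be a commutative ring. By a metric Lie algebra we mean a Lie algebra $\mf g$ over $R$, free of finite rank, with a perfect invariant symmetric bilinear form. Let $t=\sum_\alpha y_\alpha\otimes y^\alpha$ be the inverse of the form, written in dual bases, and put
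\[
f(y,y',y'')=([y,y'],y'').
\]

We recall the usual construction of weight systems~\cite{BN,CDM}, which involves no division. Let $J$ be a Jacobi diagram on an oriented line with $N$ legs. Put $t$ on each edge, contract with $f$ at each trivalent vertex, and multiply the $N$ remaining factors in the order given by the line. This defines an element $W(J)$ of filtration at most $N$ in the enveloping algebra $U(\mf g)$.

On chord diagrams $W$ satisfies the four-term relation. It also satisfies the STU relation. Hence, if $J$ is connected and has a leg, $W(J)$ is the value of $W$ on an integral combination of chord diagrams of the same degree as $J$.

The antipode $S$ of $U(\mf g)$ reverses products and is $-1$ on $\mf g$. A chord diagram $D$ has an even number of legs, so
\begin{equation}\label{eq:antipode}
W(D^*)=S(W(D)).
\end{equation}
Finally, since $\mf g$ is free, the Poincar\'e--Birkhoff--Witt theorem identifies the associated graded of $U(\mf g)$ with $\operatorname{Sym}(\mf g)$. The antipode acts on $\operatorname{Sym}^N(\mf g)$ by $(-1)^N$.

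\subsection{A Lie algebra of matrices}
Let $k=\FF_{p^4}$ and $R=k[\epsilon]/(\epsilon^2)$. For $u,v\in\FF_p^2$ put $\beta(u,v)=u_1v_2-u_2v_1$. Let $M$ be the free $R$-module with basis $(e_u)_{u\in\FF_p^2}$ and product
\[
e_ue_v=(1+\epsilon\beta(u,v))\,e_{u+v}.
\]
It is associative because $\beta$ is bilinear. The coefficient of $e_0$ is a trace $\tau$ on $M$.

Let $\mf h$ be the Lie algebra of $3\times3$ matrices over $M$, with the form $(y,y')=\tau(\operatorname{tr}(yy'))$. We index rows and columns by $\ZZ/3$, and write $E_{ij}^u$ for the matrix whose only non-zero entry is $e_u$ in position $(i,j)$. The vector dual to $E_{ij}^u$ is $E_{ji}^{-u}$, so $\mf h$ is a metric Lie algebra.

For $c\in\ZZ/3$ set
\[
Y_c^u=E_{c,c+1}^u,\qquad \overline Y_c^u=E_{c+1,c}^{-u}.
\]
When $u+v+w=0$ we have
\begin{equation}\label{eq:vertex}
\begin{aligned}
f(Y_0^u,Y_1^v,Y_2^w)&=1+\epsilon\beta(u,v),\\
f(\overline Y_0^u,\overline Y_1^v,\overline Y_2^w)&=-(1-\epsilon\beta(u,v)).
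\end{aligned}
\end{equation}
Indeed, in each case only one term of the commutator is non-zero, namely $Y_0^uY_1^v$ and $-\overline Y_1^v\overline Y_0^u$ respectively.

Choose a basis $a_1,a_2,\lambda_1,\lambda_2$ of $k$ over $\FF_p$ and put $a_0=0$. The formula
\[
\partial E_{ij}^u=(a_i-a_j+u_1\lambda_1+u_2\lambda_2)\,E_{ij}^u
\]
defines a skew-symmetric derivation of $\mf h$. Since $p$ is odd, the six differences $a_i-a_j$ with $i\neq j$ are distinct. Hence, for $i\neq j$, the eigenvalue of $E_{ij}^u$ is non-zero and is shared by no other basis vector.

We make $\partial$ inner using the double extension of Medina--Revoy~\cite{MR}. This is the metric Lie algebra $\mf g=\mf h\oplus Rd\oplus Rz$ in which $z$ is central and
\[
[y,y']_{\mf g}=[y,y']+(\partial y,y')z,\qquad [d,y]_{\mf g}=\partial y
\]
for $y,y'\in\mf h$. The vectors $d$ and $z$ are isotropic and orthogonal to $\mf h$, and $(d,z)=1$. The trilinear form $f$ of $\mf g$ restricts to that of $\mf h$.

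\subsection{A computation on $K_{3,3}$}
Consider the complete bipartite graph with black vertices $r\in\ZZ/3$ and white vertices $s\in\ZZ/3$. Give the edge $(r,s)$ the colour $r+s$, and order the three edges at each vertex by their colours $0,1,2$.

Let $P=(P_{rs})$ be a family of nine polynomials in $k[X]$. Using dual bases of $\mf h$, put the tensor
\[
\sum_\alpha P_{rs}(\partial)y_\alpha\otimes y^\alpha
\]
on the edge $(r,s)$, with the first factor at the black end. Contracting with $f$ at the six vertices gives an element $G(P)\in R$, which is $k$-linear in each $P_{rs}$.

\begin{prop}\label{prop:K33}
There are integers $1\leq m_{rs}\leq p^4-1$ with odd sum such that $G((X^{m_{rs}}))\neq0$.
\end{prop}

\begin{proof}
Let $\xi=(1,0)$ and $\zeta=(0,1)$, and consider the array
\[
(u_{rs})=\begin{pmatrix}\xi&\zeta-\xi&-\zeta\\-\xi&\xi-\zeta&\zeta\\0&0&0\end{pmatrix}.
\]
Its rows and columns have sum zero. For a triple $(u,v,w)$ with sum zero, $\beta(u,v)$ depends only on the cyclic order. This number is $1,1,0$ for the three rows and $0$ for each column. At each vertex, the cyclic order given by the colours agrees with the cyclic order of the corresponding row or column.

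Let $\mu_{rs}\neq0$ be the eigenvalue of $\partial$ on $Y_{r+s}^{u_{rs}}$, and put
\[
P_{rs}(X)=1-(X-\mu_{rs})^{p^4-1},\qquad P^-_{rs}(X)=P_{rs}(-X).
\]
As functions on $k$, these are the indicators of $\mu_{rs}$ and $-\mu_{rs}$. In particular they have no constant term.

For the family $P$, the tensor on the edge $(r,s)$ is $Y_{r+s}^{u_{rs}}\otimes\overline Y_{r+s}^{u_{rs}}$. For $P^-$ the two factors are exchanged. Formula~\eqref{eq:vertex} then gives
\[
G(P)=-(1+\epsilon)^2,\qquad G(P^-)=-(1-\epsilon)^2,
\]
so that $G(P)-G(P^-)=-4\epsilon\neq0$. When this difference is expanded in monomials, the terms of even total degree cancel. Hence some term of odd total degree is non-zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:odd}]
Take the $m_{rs}$ of Proposition~\ref{prop:K33} and let $N$ be their sum. Attach $m_{rs}$ legs along the edge $(r,s)$ of $K_{3,3}$, and glue their free ends to an oriented line in any order. The result is a connected Jacobi diagram $J$ of degree $N+3<9p^4$.

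Consider $W(J)\in U(\mf g)$ and its class in $\operatorname{Sym}^N(\mf g)$. Apply to this class the algebra homomorphism $\operatorname{Sym}(\mf g)\to R$ extending $y\mapsto(y,d)$. This amounts to labelling every leg by $d$, which inserts $\pm\operatorname{ad}_d^{m_{rs}}$ on the edge $(r,s)$. Since $m_{rs}\geq1$ and $\operatorname{ad}_d$ kills $d$ and $z$, only $\mf h$ contributes. The result is
\[
\pm G((X^{m_{rs}}))\neq0.
\]
As $N$ is odd and $2$ is invertible, it follows that $S(W(J))\neq W(J)$. By the STU relation and~\eqref{eq:antipode}, there is a chord diagram $D_0$ with $N+3$ chords such that $W(D_0)\neq W(D_0^*)$.

It remains to enforce the one-term relation, which is done by the usual deframing~\cite{BN,CDM}. Let $C=\sum_\alpha y_\alpha y^\alpha$ be the Casimir element of $\mf g$, which is central. If $D$ has $n$ chords, put
\[
\widehat W(D)=\sum_I(-C)^{n-|I|}W(D_I),
\]
where $I$ runs over the subsets of chords and $D_I$ is the corresponding subdiagram.

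Adding a chord with adjacent ends multiplies $W$ by $C$, so $\widehat W$ satisfies the one-term relation. It also satisfies the four-term relation. Indeed, the subsets containing both chords involved give four-term relations for $W$, and the other contributions cancel in pairs. By Remark~\ref{rmk:line}, $\widehat W$ is therefore defined on each $\cA_n$.

M\"obius inversion gives $W(D)=\sum_IC^{n-|I|}\widehat W(D_I)$. Hence some subdiagram $D$ of $D_0$ satisfies $\widehat W(D)\neq\widehat W(D^*)$. Since $U(\mf g)$ is killed by $p$, the element $D-D^*$ is not divisible by $p$.
\end{proof}

\section{Applications}

\subsection{Orientation of knots}
We can now prove a precise form of the alternative stated in the introduction.

\begin{thm}\label{thm:alt}
Let $p$ be an odd prime. At least one of the following holds.
\begin{enumerate}
\item The group $\cA_n$ has $p$-torsion for some $n<9p^4$, and some weight system with values in $\FF_p$ is not integrable.
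\item A rational invariant of degree less than $9p^4$ distinguishes some knot from its reverse.
\end{enumerate}
\end{thm}

\begin{proof}
Let $D$ be the diagram of Proposition~\ref{prop:odd}, and put $x=D-D^*\in\cA_n$. Suppose first that $x$ has finite order. This order is divisible by $p$, for otherwise $x$ would lie in $p\cA_n$. Then (1) follows from Theorem~\ref{thm:main}.

Suppose now that $x$ has infinite order. Then some rational weight system is non-zero on $x$, and by Kontsevich's theorem it is the symbol of an invariant $v$. If $X$ is a singular knot realizing $D$, we have $v(X)\neq v(X^*)$. Hence $v(K)\neq v(K^*)$ for one of the resolutions $K$ of $X$.
\end{proof}

One may also ask only that the maps $\varphi_n$ be injective over $\ZZ$. Theorem~\ref{thm:main} does not address this property, but it too has a consequence for orientation.

\begin{prop}
Let $p$ be an odd prime. If $\varphi_n$ is injective for all $n<9p^4$, then a Vassiliev invariant with values in $\FF_p$ distinguishes some knot from its reverse.
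\end{prop}

\begin{proof}
Keep the notation of the previous proof. The element $x$ is non-zero in $\cA_n\otimes\ZZ_{(p)}$, so $X-X^*$ is non-zero in the finitely generated module $(\cK/\cK_{n+1})\otimes\ZZ_{(p)}$. It is thus detected by an invariant $v$ with values in some $\ZZ/p^l$, and $v(K)\neq v(K^*)$ for some knot $K$. Apply Proposition~\ref{prop:compose} to a map $\ZZ/p^l\to\FF_p$ separating these two values.
\end{proof}

\subsection{Universal invariants}
A universal invariant over a commutative ring $\Lambda$ is a sequence of homomorphisms
\[
Z_n:\cK/\cK_{n+1}\longrightarrow\cA_n\otimes\Lambda
\]
such that $Z_n(\varphi_n(D))=D\otimes1$. The Kontsevich integral is one over $\QQ$.

\begin{prop}
There is a universal invariant over $\FF_p$ if and only if no $\cA_n$ has $p$-torsion. There is one over $\ZZ$ if and only if every $\cA_n$ is torsion free, and in that case rational Vassiliev invariants detect the orientation of some knot.
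\end{prop}

\begin{proof}
A universal invariant over $\FF_p$ or $\ZZ$ integrates every weight system with values in $\FF_p$, by composition. The conditions are therefore necessary by Theorem~\ref{thm:main}.

Conversely, if there is no $p$-torsion, the same theorem integrates the projections $\cA_n\to\cA_n\otimes\FF_p$. If there is no torsion at all, the splitting argument in its proof works over $\ZZ$. The last assertion follows from Theorem~\ref{thm:alt}.
\end{proof}

\begin{rmk}
Propositions~\ref{prop:compose} and~\ref{prop:torsion} use only two facts. The filtration is defined by alternating sums over cubes whose faces are again such cubes, and its graded pieces are quotients of finitely generated groups of diagrams. They therefore hold for links and string links with a fixed number of components, and for the finite type invariants of virtual knots of~\cite{GPV}. In each of these theories, $p$-torsion in the group of diagrams forces the existence of a non-integrable weight system with values in $\FF_p$.
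\end{rmk}

\end{document}
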